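# The local Calderón problem in three dimensions for form-bounded measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Schrödinger operator $-\Delta_g+q$ on an arbitrary smooth compact Riemannian three-manifold with boundary. The potential $q$ is a complex measure whose total variation is infinitesimally form-bounded. We prove that $q$ is determined by the Cauchy data on any nonempty open subset of the boundary. The result covers the whole Kato class, including $\delta$-interactions on surfaces and on fractals of dimension greater than one.

## 0. Introduction

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension three with smooth boundary, and let $q$ be a complex Radon measure on its interior. We call $q$ *admissible* if $|q|$ is infinitesimally form-bounded, that is, if for every $\epsilon>0$
$$\int|u|^2\,d|q|\le\epsilon\|\nabla u\|_{L^2}^2+C_\epsilon\|u\|_{L^2}^2,\qquad u\in C^\infty(M).\tag{0.1}$$
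Functions in $H^1(M)$ then have traces in $L^2(|q|)$. The form $\int\langle\nabla u,\nabla v\rangle\,dV_g+\int uv\,dq$ defines the operator $P=-\Delta_g+q$ and the normal derivatives of its solutions. For $\Gamma\subset\partial M$ open, the local Cauchy data are
$$\mathcal C_q^\Gamma=\bigl\{(u|_\Gamma,\partial_nu|_\Gamma):\ u\in H^1(M),\ Pu=0,\ \operatorname{supp}(u|_{\partial M})\subset\Gamma\bigr\}.\tag{0.2}$$

For a measure of one sign, (0.1) says exactly that the form of $-\Delta_g+tq$ is bounded below for every real $t$. It holds for $q\in L^{3/2}$. It also holds for every Kato measure, meaning that $\int_{B(x,\rho)}\operatorname{dist}(x,y)^{-1}d|q|(y)\to0$ uniformly in $x$ as $\rho\to0$. Thus $q$ may be a function lying in no $L^p$ with $p>1$, or a singular measure.

The question whether $\mathcal C^\Gamma_q$ determines $q$ is the local form of Calderón's problem [C80]. Greenleaf and Uhlmann [GU01] approached it through solutions concentrated near two-planes. Our main result is the following.

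**Theorem 1.** *Let $q_1,q_2$ be admissible and let $\Gamma\subset\partial M$ be open and nonempty. If $\mathcal C_{q_1}^\Gamma=\mathcal C_{q_2}^\Gamma$, then $q_1=q_2$.*

With full data in Euclidean space, uniqueness goes back to Sylvester and Uhlmann [SU87]. It has been extended to Fefferman–Phong potentials [Ch90], conormal potentials [GLU03], $\delta$-shells [CG20] and $W^{1,2}$ conductivities [CJLT26]. Partial data of special geometric types were treated in [BU02, KSU07]. Potentials in $L^{n/2}$ were treated on certain product-type manifolds in [DKS13], and for special partial data in [CT20].

The restrictions on $g$ and $\Gamma$ were removed only recently. The preprint [O26] solves the local problem for smooth metrics. Cârstea, Feizmohammadi, Krupchyk and Uhlmann [CFKU26, Cor. 1.6] prove the conclusion of Thm. 1, in all dimensions, for *bounded* potentials. This is the closest earlier result. In [FK26] there is a different proof for smooth potentials in Euclidean domains.

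Thm. 1 follows from an interior statement that involves no boundary condition. Let $(N,g)$ be a smooth connected Riemannian three-manifold without boundary, not necessarily complete. A measure on $N$ is admissible if (0.1) holds for functions supported in any given compact set. A *Green operator* for $P$ is a continuous map $G:L^2_c(N)\to H^1_{loc}(N)$ with $PG=I$ and $\int hGf=\int fGh$.

**Theorem 2.** *Let $q_1,q_2$ be admissible on $N$, with Green operators $G_1,G_2$, and let $E\subset N$ be open and nonempty. If $G_1f=G_2f$ on $E$ for all $f\in L^2_c(E)$, then $q_1=q_2$ on $N$.*

Hausdorff measure $\mathcal H^s$ on an Ahlfors regular set of dimension $s>1$ is a Kato measure. Thm. 1 and the Lebesgue decomposition therefore give the next result.

**Theorem 3.** *Let $q_i=v_i\,dV_g+a_i\,\mathcal H^{s_i}|_{Z_i}$. Here $v_i\in L^{3/2}(M)$, the set $Z_i$ is a compact Ahlfors regular subset of the interior of $M$ of dimension $s_i\in(1,3)$, and $a_i$ is bounded, measurable and nowhere zero. If $\mathcal C_{q_1}^\Gamma=\mathcal C_{q_2}^\Gamma$, then $Z_1=Z_2$, $s_1=s_2$, and $v_1=v_2$, $a_1=a_2$ almost everywhere.*

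**Remark.** The overall plan, which is to continue a mixed Green kernel toward the diagonal, is due to [O26]. The use of a negatively curved conformal metric follows [O26, CFKU26], and the two integrations by parts in Lemma 10 appear in [CFKU26].

Two ingredients are new. The main one is Proposition 8, a Carleman estimate in the pair of variables $(x,y)$ that is uniform up to the diagonal and absorbs form-bounded measures. The other is the blow-up argument of Section 1, which shows that any polynomial bound on the kernel suffices. The proof of Proposition 8 borrows Koch and Tataru's way of combining local estimates with an $L^2$ Carleman estimate [KT05]. It also uses norms of Haberman–Tataru type [HT13], and Sawyer's idea of dominating three-dimensional Carleman kernels by $|x|^{-1}$ [S84].

## 1. The mixed kernel

Write $P_i=-\Delta_g+q_i$. For a positive measure $V$ on $\mathbb R^3$, let $[V]$ be the best constant in $\int|u|^2dV\le[V]\int|\nabla u|^2dx$. A ball of radius $\rho$ has measure $O([V]\rho)$. By (0.1), a cutoff and the Sobolev inequality,
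$$[1_B|q_i|]\to0\quad\text{as the radius of the coordinate ball }B\text{ tends to }0,\tag{1.1}$$
locally uniformly. Hence Caccioppoli's inequality holds, and the Dirichlet problem is solvable on small balls. Solutions also have unique continuation from open sets, by Lemma 5 below.

We will use the following fact:
$$\text{if }(q_1-q_2)u=0\text{ for all local solutions of }P_1u=0,\text{ then }q_1=q_2.\tag{1.2}$$
Indeed, on a small ball $B$ take the solution with $u-1\in H^1_0(B)$. Then $\|\nabla u\|^2\lesssim|q_1|(B)$, so
$$|q_1-q_2|(B)=\int_B|u-1|^2\,d|q_1-q_2|\le o(1)\,|q_1|(B).$$
Now sum over a cover by such balls with bounded overlap.

A *joint solution* is an $L^2_{loc}$ function $K(x,y)$ that solves $P_2K=0$ in $x$ for almost every $y$, and $P_1K=0$ in $y$ for almost every $x$. Joint solutions lie in $H^1_{loc}$. They have unique continuation, as one sees by applying it in each variable separately.

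Off the diagonal, $G_i$ has a kernel $G_i(x,y)\in L^2_{loc}$ that solves $P_i$ in both variables. To see this, note that restriction of solutions to a smaller ball factors through $H^1\subset L^2$, so a product of two such restrictions is Hilbert–Schmidt. Scaling this argument bounds the local $L^2$ norm of $G_i$ on $\{|x-y|>\rho\}$ by a power of $1/\rho$.

Consider the following *local situation*. In coordinates about $0$ we have $g(0)=I$. On the part $E_0$ of the chart where $x_3<0$ we have $q_1=q_2$, and $G_1=G_2$ on $E_0\times E_0$. Then
$$K(x,y)=G_1(x,y)\ \ (x\in E_0),\qquad K(x,y)=G_2(x,y)\ \ (y\in E_0)\tag{1.3}$$
defines a joint solution off the diagonal.

**Theorem 4.** *In the local situation there is a ball $B$ about $0$ such that $K$ extends to a joint solution on $\{(x,y)\in B\times B:x\ne y\}$. Moreover, for some $k$,*
$$\|K\|_{L^2(\{|x-y|>\rho\})}\le C\rho^{-k},\qquad0<\rho<1.\tag{1.4}$$

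We first deduce from Thm. 4 that $q_1=q_2$ near $0$.

Let $u$ solve $P_1u=0$ on an open subset of $B$. Define
$$Tu(x)=\int K(x,y)\,P_1(\chi u)(y)\,dV_g(y),$$
where $\chi$ is a cutoff equal to $1$ near $x$. This does not depend on $\chi$, and $P_2Tu=0$. The operator $T$ is local, is continuous in $L^2_{loc}$, and equals the identity on $E_0$. Exchanging the variables gives a similar operator $T'$ from solutions of $P_2$ to solutions of $P_1$.

We claim that $T'T=I$. For solutions on all of $B$ this follows from unique continuation. These solutions approximate, in $L^2(B')$, any solution defined near a closed ball $B'\subset B$. Indeed, suppose $h\in L^2(B')$ annihilates them. Then $G_1h$ vanishes outside $\overline B$, hence outside $B'$, so $h$ annihilates every solution near $B'$. The claim follows.

Let $B_0=\frac14B$, of radius $\rho_0$. For $x\in B_0$ and $\rho<\rho_0$ put
$$K_{x,\rho}(X,Y)=\rho K(x+\rho X,x+\rho Y),\qquad\mathcal N(x,\rho)=\|K_{x,\rho}\|_{L^2(|X|<1,\ 1<|X-Y|<2)}.$$
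After increasing $k$, we have $\mathcal N\lesssim\rho^{-k}$. Suppose that $\rho_i\to0$, $N_i\ge1$, and
$$\mathcal N(x_i+\rho_iX,a\rho_i)\le CN_i\max(1,a^{-k})\tag{1.5}$$
for $(X,a)$ in any compact subset of $\mathbb R^3\times(0,\infty)$ and $i$ large, with a fixed $C$.

By (1.1) and Caccioppoli's inequality, a subsequence of $K_{x_i,\rho_i}/N_i$ converges in $L^2_{loc}$ off the diagonal. The limit $K_\infty$ is harmonic in each variable for a constant metric, which we may take to be Euclidean, and
$$|K_\infty|\lesssim|X-Y|^{-1}\max(1,|X-Y|^{-k}).$$
It defines operators $T_\infty,T'_\infty$ on harmonic functions. On any ball, an entire harmonic function is a limit of solutions of the rescaled equations. Therefore
$$T'_\infty T_\infty=\lim N_i^{-2}.\tag{1.6}$$

*The function $\mathcal N$ is bounded for $x\in\frac12B_0$.* Suppose it is not. The supremum of
$$\operatorname{dist}(x,\partial B_0)^{2k}\,\min(1,i\rho)^k\,\mathcal N(x,\rho)$$
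is then finite for each $i$ and tends to infinity with $i$. Choose $(x_i,\rho_i)$ attaining at least half of it, and set $N_i=\mathcal N(x_i,\rho_i)$. Then $N_i\to\infty$ and $\operatorname{dist}(x_i,\partial B_0)^2/\rho_i\to\infty$, so (1.5) holds. The limit $K_\infty$ is nonzero, and $T_\infty'T_\infty=0$.

The function $K_\infty(X,\cdot)$ tends to zero at infinity and has a pole of bounded order at $X$. It is thus a finite sum of multipoles. Hence $T_\infty$ is a nonzero differential operator whose symbol $a(X,\zeta)$ is a harmonic polynomial in $\zeta$, with coefficients real-analytic in $X$. The same is true of $T'_\infty$.

Apply $T'_\infty T_\infty$ to $e^{\zeta\cdot X}$ with $\zeta\cdot\zeta=0$. It follows that the product of the two leading symbols vanishes on this cone. But $\zeta\cdot\zeta$ is irreducible and divides no nonzero harmonic polynomial. So at each $X$ one of the two leading symbols is zero, and by analyticity one of them is identically zero. This is a contradiction.

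Now take $N_i=1$ and $x_i\in\frac14B_0$. Every limit satisfies $|K_\infty|\lesssim|X-Y|^{-1}$ and is harmonic in both variables. It is therefore a constant $c$ times the fundamental solution, and $c=\pm1$ by (1.6).

Thus, for small $\rho$, the kernel $K_{x,\rho}$ is close to plus or minus the fundamental solution, uniformly in $x\in\frac14B_0$. By continuity the sign does not depend on $x$. It is positive in $E_0$, where $T=I$. Hence $c=1$ always.

Blowing up at common Lebesgue points of $u$ and $Tu$ now gives $Tu=u$ on $\frac14B_0$. So $(q_1-q_2)u=0$ there, and $q_1=q_2$ near $0$ by (1.2).

**Proof of Thm. 2.** Let $P_1u=0$ on a ball in $E$, and let $f=P_1(\chi u)\in L^2_c(E)$. Then $G_2f=G_1f=\chi u$ on $E$, so $(q_1-q_2)\chi u=0$. By (1.2), $q_1=q_2$ on $E$.

Let $E'$ be a component, meeting $E$, of the largest open set on which $q_1=q_2$. Unique continuation and symmetry give $G_1=G_2$ on $E'\times E'$. If $E'\ne N$, some coordinate ball in $E'$ touches $\partial E'$. Flattening its boundary at a point of contact puts us in the local situation. So $q_1=q_2$ near that point, a contradiction. ∎

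**Proof of Thm. 1.** Attach a smooth cap $E$ to $M$ along a relatively compact part of $\Gamma$, and call the result $M'$. Extend $g$ smoothly, and extend both $q_i$ by the same $q_0\in C_c^\infty(E)$. By (0.1), the two Dirichlet problems on $M'$ are Fredholm of index zero.

We may choose $q_0$ so that both are uniquely solvable. Indeed, a nonzero null function $u$ cannot vanish on $E$, so $\int hu^2\ne0$ for some $h\in C^\infty_c(E)$. Adding a small multiple of $h$ to $q_0$ lowers the dimension of that kernel and does not raise the other.

Let $G_i$ be the inverses, and let $f\in L^2_c(E)$. The Cauchy data of $G_1f|_M$ belong to $\mathcal C^\Gamma_{q_1}$. Replace $G_1f$ in $M$ by a solution of $P_2$ with the same data. The resulting function lies in $H^1_0(M')$ and solves $P_2u=f$, so it equals $G_2f$. Thus $G_1f=G_2f$ on $E$, and Thm. 2 applies. ∎

## 2. Continuation to the diagonal

In this section we reduce Thm. 4 to two estimates, Lemma 5 and Proposition 8. Both are proved in Section 3.

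Call a smooth function $\psi$ *pseudoconvex* if $d\psi\ne0$ and $\operatorname{Hess}\psi$ has positive trace on each two-plane containing $\nabla\psi$. This condition is conformally invariant, and it is stable under small perturbations of $\psi$ and $g$.

**Lemma 5.** *Let $q$ be admissible, and let $\psi$ be pseudoconvex near a compact subset of a chart. For large $\tau$ we have $\|e^{\tau\psi}u\|_{L^2}\le C\|e^{\tau\psi}Pu\|_{L^2}$ for all $u\in H^1$ supported in that set with $Pu\in L^2$.*

Let $U_0,U\subset U_1$, and let $\chi\in C_c^\infty(U_1)$ equal $1$ on $U$. Suppose $\psi$ is pseudoconvex on $\operatorname{supp}\chi$. Suppose also that, for some $a<b<c$,
$$\psi\le c\text{ on }\operatorname{supp}\chi,\qquad\psi\ge b\text{ on }U,\qquad\operatorname{supp}d\chi\subset\{\psi<a\}\cup U_0.$$
Apply Lemma 5 to $\chi u$, where $Pu=0$, and optimize in $\tau$. This gives
$$\|u\|_{L^2(U)}\le C\|u\|_{L^2(U_0)}^{\alpha}\|u\|_{L^2(U_1)}^{1-\alpha},\qquad\alpha=\frac{b-a}{c-a}.\tag{2.1}$$
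In particular, three-ball inequalities and unique continuation hold.

The next lemma uses the common basis method, as in [Z82, O26].

**Lemma 6.** *Suppose the inequality in (2.1) holds for $P_2$ on $(U_0,U,U_1)$ with exponent $\alpha$, and for $P_1$ on $(U_0',U',U_1')$ with exponent $\beta$. Suppose $U_1'$ is connected and $\alpha+\beta>1$. Then each $L^2$ joint solution $K$ on $(U_0\times U_1')\cup(U_1\times U_0')$ agrees on $(U\cap U_0)\times U'$ with a joint solution on $U\times U'$.*

*Proof.* Let $R$ be restriction to $U_0$ of $L^2$ solutions on $U_1$. For $y\in U_1'$, the function $K(\cdot,y)$ lies in the closure of the range of $R$. This is true for $y\in U_0'$, and follows on $U_1'$ by unique continuation.

Write $K=\sum_{m\ge0}K_m$, using the spectral projections of $RR^*$ onto $(4^{-m-1},4^{-m}]$ in the variable $x$. Each $K_m$ is a joint solution, and it extends in $x$ to $U_1$ at the cost of a factor $2^{m+1}$ in norm. Also
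$$\|K_m\|_{U_0\times U_1'}\lesssim1,\qquad\|K_m\|_{U_0\times U_0'}\lesssim2^{-m}.$$
Using (2.1) in $y$ and then in $x$ gives $\|K_m\|_{U\times U'}\lesssim2^{m(1-\alpha-\beta)}$, which is summable. ∎

**Lemma 7.** *Let $d$ be the distance function of a metric conformal to $g$. Suppose the curvature is negative along the short geodesic from $x_0$ to $y_0\ne x_0$. Then a joint solution defined on $\{d>d(x_0,y_0)\}$ near $(x_0,y_0)$ extends to a neighborhood of that point.*

*Proof.* Let $f$ be the signed distance to the surface formed by the geodesics normal to the segment at its midpoint, with $f(y_0)>0$. By the Riccati equation, $\operatorname{Hess}f$ restricted to $(\nabla f)^\perp$ is positive at $y_0$ and negative at $x_0$. So for small $c>0$ the functions
$$\psi_1=f(x_0)-f(x)-c|x-x_0|^2,\qquad\psi_2=f(y)-f(y_0)-c|y-y_0|^2$$
are pseudoconvex. Take coordinates centered at $x_0$ and $y_0$ with $x_1=\psi_1$ and $y_1=\psi_2$. Since $f(y)-f(x)\le d(x,y)$, the solution is defined where $x_1+y_1>-2c_1|x|^2$, for some $c_1>0$.

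Choose $c_2>0$ so that $\psi=x_1-c_2|x|^2$ is pseudoconvex near $0$. For small $h$ put $\gamma=c_1h$, and near $0$ define
$$U_1=\{\psi>-(1+\gamma)h,\ x_1<2h\},\qquad U_0=U_1\cap\{x_1>h\}.$$
Let $U$ be a very thin box around the segment $-\gamma h/16<x_1<(1+\gamma/16)h$ of the $x_1$-axis. Then (2.1) holds with levels $-(1+\gamma/2)h$, $-\gamma h/8$ and $(1+\gamma/8)h$. The exponent is
$$\alpha=\frac{1+3\gamma/8}{2+5\gamma/8}>\frac12.$$

Do the same in $y$. On the resulting cross we have $x_1+y_1>-c_1h^2$. The condition $x_1+y_1>-2c_1|y|^2$ also guarantees that the solution is defined, if $c_1$ is small. So the closure of the cross lies in its domain, and Lemma 6 applies. The extension agrees with the given solution on the convex set $(U\times U')\cap\{x_1+y_1>0\}$. Hence it agrees on $\{d>d(x_0,y_0)\}$ near the point. ∎

We now prove Thm. 4 in three steps. Dilating the coordinates preserves the local situation. It makes $g$ as close to Euclidean as we wish on as large a ball as we wish.

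**Step 1: fixed separation.** *Given $\epsilon>0$, after a dilation $K$ extends to $\{|x|,|y|<1,\ |x-y|>\epsilon\}$.*

Let $L$ be large. First take
$$U_1=\{|x|<L/4\},\qquad U_1'=\{L/2<|y|<4L\},$$
and let $U_0,U_0'$ be their lower halves. On $U'=\{3L/4<|y|<3L\}$, a chain of three-ball inequalities gives an absolute exponent $\beta>0$. On $U=\{|x|<cL\}$, use the weight $-x_3+3x_3^2-|x|^2$ in the variable $x/L$, cutting off at $x_3/L\approx-3c$. This gives $\alpha\to1$ as $c\to0$. So $K$ extends to $U\times U'$ for an absolute $c>0$.

Next let $z\in\{-3e_3,\ e_1-3e_3,\ e_2-3e_3\}$ and $2\le R\le6$. For small $\epsilon'$ and $\gamma$, let $U_0,U,U_1$ be the balls about $z$ of radii $1$, $R$ and $cL/2$. Let $U_0',U',U_1'$ be the sets where $|y-z|$ lies in $(L,2L)$, $(R+\epsilon',L)$ and $(1+\gamma,2L)$, respectively.

The weights $\mp\log|x-z|+\gamma\log^2|x-z|$ are pseudoconvex on these annuli. As $\gamma\to0$ they give exponents tending to
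$$\alpha=1-\frac{\log R}{\log(cL/2)},\qquad\beta=\frac{\log(R+\epsilon')}{\log L}.$$
Choose $L$ large, then $\gamma$ small, then the dilation. We get $\alpha+\beta>1$ for all $R$. So $K$ extends to each product $U\times U'$ and, symmetrically, to each $U'\times U$. Every one of these extensions satisfies (1.3), by unique continuation.

Any two of them, with centers $z$ and $z'$, agree on their overlap. Indeed, rotating $y$ about a horizontal line through $z$ and $z'$ keeps $(x,y)$ in the overlap and brings $y$ into $E_0$. Finally, the three distances $|x-z|$ embed the unit ball in a bi-Lipschitz way. So the products cover $\{|x-y|>C\epsilon'\}$, which completes Step 1.

**Step 2: reaching the diagonal.** Fix a small absolute $\delta>0$. For $0<a\le\delta$ and large $\sigma$, set
$$t=x_3+x_1^2+x_2^2,\qquad\mathcal O_a=\{x_3>-\delta,\ t<a\},\qquad\varphi=\sigma(a-t)^2,\qquad\tilde g=e^{2\varphi}g.$$
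Let $d$ be the distance for $\tilde g$. On the set $\{a-t\ge\frac12\sigma^{-1/2},\ x_3>-2\delta\}$, the curvature of each two-plane $\Pi$ satisfies
$$e^{2\varphi}\sec_{\tilde g}\Pi=\sec_g\Pi-\operatorname{tr}_\Pi\operatorname{Hess}\varphi-|\nabla_{\Pi^\perp}\varphi|^2\le C-\sigma|\nabla t|^2+C\sigma\delta\le-1.\tag{2.2}$$
When $0<\sigma|x-y|\ll1$, the function $d$ is smooth and comparable to $e^{\varphi(x)}|x-y|$. It increases as $y$ moves radially away from $x$.

Suppose $K$ is defined for $x\in\mathcal O_a$, $|x-y|>\epsilon$. Put $\sigma=\epsilon^{-1/2}$. Consider open sets of pairs, with $x\in\mathcal O_a$, that contain this domain and $\{x\in E_0,\ y\ne x\}$, and are stable under moving $y$ radially outward. Extensions of $K$ to two such sets agree on their intersection, by unique continuation. So there is a largest such set carrying an extension.

Let $Z$ be its complement over $\{x_3\ge0,\ t\le a-\sigma^{-1/2}\}$. This set is compact. By Lemma 7 and maximality, a positive maximum of $d$ on $Z$ can occur only where $t(x)=a-\sigma^{-1/2}$. There $\varphi=1$, so $d\lesssim\epsilon$. Hence $|x-y|\lesssim\epsilon e^{-\varphi(x)}$ on $Z$.

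We may therefore replace $(a,\epsilon)$ by $(a-C\epsilon^{1/4},\epsilon/2)$. Start from $a=\delta$ with $\epsilon$ small, fix the dilation given by Step 1, and iterate. This extends $K$ to $x\in\mathcal O_{\delta/2}$, $|y|<1$, $y\ne x$.

**Step 3: the polynomial bound.** Let
$$\mathcal D=\{(x,y):\ x\in\mathcal O_a,\ \varphi(x)>1,\ 0<|x-y|<\sigma^{-100}\}.$$

**Proposition 8.** *There are constants $\sigma_0,j_0,C$ with the following property. Let $\sigma\ge\sigma_0$, $j\ge j_0$ and $d_0>0$, and define $W$ by*
$$e^{-W}=(d/d_0)^{-j}+(d/d_0)^{-20j}.$$
*If $F\in H^1$ has compact support in $\mathcal D$, then*
$$\|e^WF\|_{L^2}\le e^{C\sigma}\bigl(\|e^WP_{2,x}F\|_{L^2}+\|e^WP_{1,y}F\|_{L^2}\bigr).\tag{2.3}$$

The useful feature of this weight is that $W$ is concave in $\log d$. For $a\le\delta/3$, let
$$m(a,s)=\log\bigl(2+\|K\|_{L^2(x\in\mathcal O_a,\ e^{-s}<|x-y|<1/4)}\bigr).$$
On $\mathcal D\cap\{d>1\}$ we have $|x-y|>e^{-C\sigma}$ and $\varphi>2$. Consider the two zones of this set where $|x-y|>\frac12\sigma^{-100}$ or $x_3<-\delta/2$. In the second zone $K=G_1$. So in both zones the norm of $K$ is at most $e^{m_0}$, where
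$$m_0=m(a,101\log\sigma)+C\sigma.$$
For $h>0$ put
$$n(h)=\log\bigl(e^{m_0}+\|K\|_{L^2(\mathcal D\cap\{\log d>h\})}\bigr).$$
This function is bounded, by Step 2, and it equals $m_0$ for $h>C_1\sigma$.

Apply (2.3) to $F=\chi K$ with $d_0=e^h$. Here $\chi$ is supported in $0.6h<\log d<1.9h$. It equals $1$ on $\frac23h\le\log d\le1.6h$, except that it is also cut off inside the two zones. By Caccioppoli's inequality,
$$n(h)\le C(\sigma+|\log h|)+\max\{n(h/2)-6jh,\ n(3h/2)+jh\}.\tag{2.4}$$

Let $\beta(h)=C_2\sigma^2/h$. We claim that $n\le m_0+1+\beta$ if $C_2$ is large. If not, choose $h\le C_1\sigma$ at which $n-\beta$ is within $1$ of its supremum. Then
$$n(h/2)\le n(h)+1+\beta(h),\qquad n(3h/2)\le n(h)+1-\beta(h)/3.$$
Take $j=\beta(h)/4h$, which is at least $j_0$. Now (2.4) gives $\beta(h)/12\le1+C(\sigma+|\log h|)$. This is false for large $C_2$, and the claim follows.

Given a small $\eta>0$ and a large $s$, use the claim with $\sigma=3s/\eta^2$ and $h=3s/2$. On $\mathcal O_{a-\eta}$ we have $\varphi\ge3s$, so
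$$m(a-\eta,s)\le m\bigl(a,101\log(3s/\eta^2)\bigr)+Cs\eta^{-4}.\tag{2.5}$$
Iterate (2.5) with $s=2^i$ and $\eta=i^{-2}$, starting from $a=\delta/3$ and a large value of $i$. This gives $m(\delta/4,s)\lesssim s^2$. One more use of (2.5), with $\eta=\delta/8$, gives $m(\delta/8,s)\lesssim s$. That is (1.4).

It remains to prove Lemma 5 and Proposition 8.

## 3. $L^2$ estimates

Write $\xi=(\xi_1,\xi')\in\mathbb R\times\mathbb R^2$. The dimension enters through the following lemma.

**Lemma 9.** *Let $p(\xi)=|\xi|^2+i\lambda\xi_1+c$ with $c\in\mathbb C$, and let $0<\lambda,\kappa\le\Lambda$. Suppose $\hat u$ is supported in $B(\xi^0,\kappa)$ with $|\xi^0|\le\Lambda$, and put $\rho=|(\xi^0)'|$. Then*
$$\int|u|^2dV\lesssim[V]\,\frac\Lambda\lambda\,\frac\kappa{\kappa+\rho}\int|p|\,|\hat u|^2\,d\xi.$$

*Proof.* Multiplying $u$ by $e^{-ix\cdot\xi^0}$ shows that
$$\int|u|^2dV\le[V]\,\kappa^2\|u\|^2.\tag{3.1}$$
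This suffices if $|\operatorname{Im}c|>4\lambda\Lambda$. Otherwise, put $a=-\operatorname{Im}c/\lambda$ and $b=-a^2-\operatorname{Re}c$. On the ball,
$$p_0(\xi):=\Lambda|\xi_1-a|+\bigl||\xi'|^2-b\bigr|\lesssim(\Lambda/\lambda)\,|p(\xi)|.$$
The part of $\hat u$ where $p_0\ge\Lambda\kappa$ is again covered by (3.1). On the rest, $1/p_0$ is dominated by the sum over dyadic $h\lesssim\Lambda\kappa$ of
$$h^{-1}\,\chi\Bigl(\frac{\Lambda(\xi_1-a)}h\Bigr)\,\chi\Bigl(\frac{|\xi'|^2-b}h\Bigr)\,\chi\Bigl(\frac{|\xi'-(\xi^0)'|}\kappa\Bigr),$$
where $\chi$ is a bump function equal to $1$ on $[-1,1]$.

The support of this term has volume $O(\theta h^2/\Lambda)$, where $\theta=\kappa/(\kappa+\rho)$. Each derivative costs $O(\Lambda/h)$. So its kernel is $O\bigl(\theta\,(h/\Lambda)(1+h|x|/\Lambda)^{-2}\bigr)$, and the sum of the kernels is $O(\theta/|x|)$. The dual form of the definition of $[V]$ says that the kernel $|x-y|^{-1}$ is bounded on $L^2(V)$, with norm $4\pi[V]$. The lemma follows by duality. ∎

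**Proof of Lemma 5.** Let $L=e^{\tau\psi}\Delta_ge^{-\tau\psi}$. Put $V=|q|/\epsilon$, where $\epsilon=\epsilon(\tau)\to0$ is chosen so that $[1_BV]\le1$ on balls of radius $O(\tau^{-1/2})$. We first show that if $v\in H^1$ has compact support and $Lv=hV+e$, then
$$\|v\|_{L^2(V)}\lesssim\|h\|_{L^2(V)}+\tau^{-3/4}\|e\|+\tau^{3/4}\|v\|.\tag{3.2}$$

Take a partition of unity $\chi_c$ at scale $\tau^{-1/2}$. Let $L_c$ be $L$ with its coefficients frozen on the ball $B_c$ supporting $\chi_c$. Call its symbol $p_c$, and set $m_c=|p_c|+\tau^{3/2}$. The multiplier $m_c^{-1/2}$ maps $L^2$ boundedly to $L^2(1_{B_c}V)$. For $|\xi|\lesssim\tau$ this is Lemma 9, and for $|\xi|\gg\tau$ it is the definition of $[V]$.

Let $H^s_\tau$ carry the weight $(\tau+|\xi|)^s$. We have $m_c\gtrsim\tau^{-1/2}(\tau+|\xi|)^2$ and
$$\|L_c\chi_cv-\chi_cLv\|_{H^{-1}_\tau}\lesssim\tau^{-1/2}\|v\|_{H^1_\tau(B_c)}.$$
Write $\chi_cv=m_c^{-1}(|p_c|+\tau^{3/2})\chi_cv$ and sum the squares over $c$. This gives (3.2) with the extra term $\tau^{-1/4}\|v\|_{H^1_\tau}$. That term is removed by the elliptic estimate $\|v\|_{H^1_\tau}\lesssim\tau\|v\|+\|Lv\|_{H_\tau^{-1}}$.

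The inequality (3.2) also holds for the transpose of $L$. By the Hahn–Banach theorem we can therefore write $hV=Lv_1+e_1$ near the given compact set, with
$$\tau^{3/4}\|v_1\|+\tau^{-3/4}\|e_1\|\lesssim\|h\|_{L^2(V)}.$$
For pseudoconvex $\psi$, Hörmander's estimate [H63, Ch. VIII] states that $\tau^{3/2}\|f\|\lesssim\|Lf\|$ for compactly supported $f$ and large $\tau$. Apply it to $f=v-\chi v_1$, with $\chi=1$ near the compact set. On $\operatorname{supp}d\chi$ we have $Lv_1=-e_1$, so $\|[L,\chi]v_1\|\lesssim\tau^{1/4}\|h\|_{L^2(V)}$. Together with (3.2), this yields
$$\|v\|_{L^2(V)}+\tau^{3/4}\|v\|\lesssim\|h\|_{L^2(V)}+\tau^{-3/4}\|e\|.$$
For $v=e^{\tau\psi}u$ we may take $e=-e^{\tau\psi}Pu$ and $|h|\lesssim\epsilon|v|$. The first term on the right is then absorbed. ∎

The rest of this section proves Proposition 8 by a similar scheme. Implicit constants are independent of $\sigma$, $j$, $a$, $d_0$ and $F$. Modify $g$ and $\varphi$ by fixed cutoffs outside $\{|x|<1/2\}$, so that $\tilde g$ is complete on $\mathbb R^3$. From now on, $\Delta_x$ and $\Delta_y$ are the Laplacians of $\tilde g$, and $\varphi$ means $\varphi(x)$.

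**Operators.** We work where $0<r<8\sigma^{-100}$, and use the notation
$$z=y-x,\quad r=|z|,\quad D=\partial_x+\partial_y,\quad\lambda=\frac jr,\quad\ell=\frac r{\sqrt j},\quad\nu=j\sigma,\quad\mu=j\sigma^4.$$
Thus $D$ differentiates in $x$ at fixed $z$, and $\lambda\ell=\sqrt j$. The letter $b$ denotes any coefficient satisfying $|D^\alpha(r\partial_y)^\beta b|\lesssim\sigma^{|\alpha|}$. The symbol $R_k$ denotes any polynomial of degree at most $k$ in $\lambda^{-1}\nabla_{x,y}$ with such coefficients.

Let $\Box=\Delta_x-\Delta_y$. This is the wave operator of the metric $\tilde g\oplus(-\tilde g)$. The gradient of $d$ for that metric is $X=(\nabla_xd,-\nabla_yd)$, and $Xd=0$. Hence
$$[\Box,\theta(d)]=2\theta'(d)\bigl(X+\tfrac12\Box d\bigr).\tag{3.3}$$
Let $\mathsf P$ be parallel transport from $x$ to $y$, and let $\nabla_y^\perp$ be the part of $\nabla_y$ orthogonal to $\nabla_yd$. Using $\tilde g$-orthonormal frames, define
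$$Q=e^{2\varphi}\Box,\qquad\mathcal M=e^\varphi(X+\tfrac12\Box d),\qquad\mathcal H=e^\varphi(\nabla_y+\mathsf P\nabla_x),\qquad\mathcal T=e^\varphi\nabla_y^\perp.$$
The last three operators commute with functions of $d$.

Rescaled by $r$ about $x$, the metric $e^{-2\varphi(x)}\tilde g$ is $g(x)+\sigma rb$. Its curvature is $(\sigma r)^2b$, and the covariant derivative of its curvature is $(\sigma r)^3b$. Smooth dependence of geodesics on the metric gives $d=e^\varphi rb$ and $\mathsf P=I+\sigma rb$. By the Jacobi equation, $\Delta_xd$ and $\Delta_yd$ both equal $2/d-\frac d3\operatorname{Ric}(\nabla_xd,\nabla_xd)$ up to $d^{-1}(\sigma r)^3b$. Consequently
$$\begin{gathered}\Box d=d^{-1}(\sigma r)^3b,\qquad Q=g^{ik}(x)D_i(D_k-2\partial_{y_k})+\lambda\nu R_2,\\ \mathcal M,\ \mathcal H=bD+\nu R_1,\qquad D=b\mathcal H+\nu b\lambda^{-1}\partial_y.\end{gathered}\tag{3.4}$$

**Norms.** A weight $w>0$ is *moderate* if $|D^\alpha\nabla^\beta w|\lesssim\nu^{|\alpha|}\lambda^{|\beta|}w$. A *power weight* is a constant multiple of $d^\tau e^{c\varphi}b$, where $|\tau|\approx j$, $c$ is bounded and $b\gtrsim1$. Power weights are moderate, and so is $e^W$. For a power weight,
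$$wQw^{-1}=g^{ik}(x)D_i(D_k-2\partial_{y_k})+\lambda bD+\lambda\nu R_2.\tag{3.5}$$

Let $A$ be convolution in $x$, at fixed $z$, with symbol $\mu^{-1/2}a_0(\xi/\mu)$. Here $a_0$ is a positive elliptic symbol of order $-1/2$ whose kernel is supported in the unit ball. (Multiply the Bessel kernel by a positive definite bump function.) For a moderate weight $w$, put
$$\|v\|_-=\|\ell^{1/2}Awv\|,\qquad\|v\|_+=\|\ell^{-1/2}A^{-1}wv\|,$$
$$|||v|||=\|\ell^{-1}(Dv,\nu v)\|_-,\qquad\|v\|_H=\|w(\nabla v,\lambda v)\|.$$
An extra subscript $k$ means that the derivatives $(\lambda^{-1}\nabla)^\alpha v$ with $|\alpha|\le k$ are included. Comparing symbols gives
$$|||v|||\lesssim\|v\|_+\lesssim\sigma^3|||v|||,\qquad\|v\|_+\lesssim\|v\|_H.\tag{3.6}$$

Multiplication by a function $h$ with $|h|+|Dh|/\mu\lesssim1$ is bounded in the norms $\|\cdot\|_\pm$. For a family of such functions with bounded overlap, the bounds are square-summable. Both facts follow from $L^2$ and $H^1$ by interpolation and duality. If $|D^\alpha h|\lesssim\kappa^{|\alpha|}$ with $\kappa\le\mu$, then the pseudodifferential calculus in the variable $\mu x$ gives
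$$\|[A,h]v\|\lesssim(\kappa/\mu)\|Av\|.\tag{3.7}$$

Let $V=\epsilon^{-1}(|q_1|+|q_2|+\sigma^2dx)$, with the $q_i$ restricted to the unit ball. By (1.1) we can choose $\epsilon=\epsilon(\sigma)\to0$ so that $[1_BV]\le1$ for all balls $B$ of radius $\sigma^{-2}$. Define
$$\mathcal V=V\otimes dy+dx\otimes V,\qquad V^\sharp(x,y)=(V*k_\lambda)(x)+(V*k_\lambda)(y).$$
Here $k_\lambda(x)=\lambda^3(1+c^2\lambda^2|x|^2)^{-2}$, with $c$ so small that $|\nabla\log V^\sharp|\le\lambda/10$. Write
$$\|v\|_{\mathcal V}=\|wv\|_{L^2(\mathcal V)},\qquad S(v)=\|(V^\sharp)^{1/2}wv\|.$$
Localizing at scale $1/\lambda$ shows that
$$V^\sharp\lesssim\lambda^2,\qquad\|v\|_{\mathcal V}+S(v)\lesssim\|v\|_H.\tag{3.8}$$

An operator $\Sigma$ is *smoothing* if its kernel $k$ is supported within $O(1/\lambda)$ of the diagonal of $\mathbb R^6\times\mathbb R^6$ and satisfies
$$|(D+D')^\alpha\nabla^\beta k|\lesssim\nu^{|\alpha|}\lambda^{6+|\beta|}.$$
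Here the prime refers to the second argument, and $\nabla$ acts on both arguments. This class is stable under composition, transposition, multiplication by $R_k$ and conjugation by moderate weights. Also, $\nu^{-1}[D,\Sigma]$ is smoothing. Schur's test and interpolation therefore give
$$\begin{gathered}\|\Sigma v\|_{\pm,k}\lesssim\|v\|_\pm,\qquad|||\Sigma v|||_k\lesssim|||v|||,\\ \|\Sigma v\|_{H,k}\lesssim\|\lambda wv\|,\qquad\|\Sigma v\|_{\mathcal V}+S(\Sigma v)\lesssim S(v).\end{gathered}\tag{3.9}$$

The first of the next two lemmas uses the negative curvature and does not involve the potentials.

**Lemma 10.** *Let $w=e^{W+3\varphi/2}$. Let $v\in C_c^\infty$ be supported over an $O(1/\sigma)$-neighborhood of $\mathcal O_a\cap\{\varphi>1\}$. Then*
$$\|\lambda\mathcal Mv\|_-+\|\ell^{-1}\mathcal Hv\|_-+\sigma^{-1}|||v|||\lesssim\|Qv\|_-+\|\ell e^{2\varphi}\Delta_yv\|_-+\sigma^{-3}|||v|||_2.\tag{3.10}$$

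*Proof.* We may take $v$ real. Let $\omega(d)=e^{2W}$, so that $\omega'\approx j\omega/d$. Put $Y=(\nabla_xv,-\nabla_yv)$. Integration by parts with respect to $dV_{\tilde g}\,dV_{\tilde g}$ gives
$$\int\omega'|Xv|^2+\omega\operatorname{Hess}d(Y,Y)=-\int\omega\,\Box v\,\bigl(X+\tfrac12\Box d\bigr)v+\frac14\int\Box(\omega\Box d)\,v^2.$$
By (3.3) and (3.4), $|\Box(\omega\Box d)|\lesssim j\omega d^{-3}(\sigma r)^3$. In particular $\omega''$ does not appear, and this is why the concavity of $W$ is harmless.

The Hessian term is the index form of the normal Jacobi field whose endpoint values are the normal parts of $Y$. By (2.2),
$$\operatorname{Hess}d(Y,Y)\gtrsim d^{-1}\bigl(|(\nabla_yv+\mathsf P\nabla_xv)^\perp|^2+r^2|\nabla_y^\perp v|^2\bigr).$$
The remaining component of $\nabla_yv+\mathsf P\nabla_xv$ is $-Xv$. Apply the Cauchy–Schwarz inequality and pass to Lebesgue measure. We obtain
$$\bigl\|\ell^{1/2}w\,(\lambda\mathcal Mv,\ \ell^{-1}\mathcal Hv,\ r\ell^{-1}\mathcal Tv)\bigr\|\lesssim\|\ell^{1/2}wQv\|+\|(j\sigma^3r/\ell)^{1/2}wv\|.\tag{3.11}$$

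Next let $\omega_1>0$ be any weight such that $|\partial_y\omega_1|\lesssim\lambda\omega_1$ and whose radial derivative in $y$ is $\gtrsim\lambda\omega_1$. Fix $x$, and pair $\Delta_yv$ with $\omega_1\partial_dv$ in geodesic polar coordinates. The result is
$$-\tfrac12\int\partial_d\omega_1\bigl(|\partial_dv|^2-|\nabla_y^\perp v|^2\bigr)-\int(\nabla_y^\perp\omega_1\cdot\nabla_y^\perp v)\,\partial_dv+O\Bigl(\int d^{-1}\omega_1|\nabla_yv|^2\Bigr).$$
For large $j$, this identity and Hardy's inequality in $d$ give
$$\int\omega_1\bigl(|v|^2+|\lambda^{-1}\partial_yv|^2\bigr)\lesssim\int\omega_1\bigl(|\lambda^{-1}\mathcal Tv|^2+|\lambda^{-2}e^{2\varphi}\Delta_yv|^2\bigr).\tag{3.12}$$

Now apply (3.11), and (3.12) with $\omega_1=j^2w^2/\ell$, to the function $w^{-1}Awv$. We must estimate the commutators with $A$. By (3.3) and (3.5),
$$wQw^{-1}=\lambda R_1D+\lambda\nu R_2+\lambda h\,w\mathcal Mw^{-1},\qquad|D^\alpha h|\lesssim\nu^{|\alpha|}.$$
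By (3.4) and (3.7), the commutators arising in (3.11) contribute at most a constant times
$$\frac\sigma\mu\sqrt j\,|||v|||_2+\frac\nu\mu\|\lambda\mathcal Mv\|_-\le\sigma^{-3}\bigl(|||v|||_2+\|\lambda\mathcal Mv\|_-\bigr).$$
Those arising in (3.12) contribute $O\bigl((\nu/\mu)\|j\ell^{-1}v\|_{-,2}\bigr)=O(\sigma^{-4}|||v|||_2)$. The last term of (3.11) is $O(\sigma^{-3}|||v|||)$.

Thus the right side of (3.10) controls $\|\lambda\mathcal Mv\|_-$, $\|\ell^{-1}\mathcal Hv\|_-$ and $\|j\ell^{-1}(v,\lambda^{-1}\partial_yv)\|_-$. By the last formula in (3.4), these in turn control $\sigma^{-1}|||v|||$. ∎

The second lemma is local and brings in the measure. Let
$$\|e\|_*=\inf\bigl\{\|(V^\sharp)^{-1/2}we_1\|+\|e_2\|_-:\ e=e_1+e_2\bigr\}.$$

**Lemma 11.** *For a power weight $w$, a smoothing operator $\Sigma$ and $v\in C^\infty_c$,*
$$\|\Sigma v\|_{\mathcal V}\lesssim\|Qv\|_*+\|v\|_{+,2},\tag{3.13}$$
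$$S(\Sigma\lambda^{-1}\mathcal Tv)\lesssim\|Qv\|_-+\|\ell^{-1}\mathcal Hv\|_-+\sigma^{-1}|||v|||_2.\tag{3.14}$$

*Proof.* Divide the $(x,z)$-space into cells of side $\sigma^{-2}j^{-1/2}$ in $x$ and of side comparable to $\ell$ in $z$. Let $\chi_c$ be an adapted partition of unity, and set $u=wv$ and $u_c=\chi_cu$. In the Fourier multipliers below, $r$, $\lambda$ and $\ell$ take their values at the center of the cell.

Freeze the coefficients of $wQw^{-1}$ at the center. Call the resulting operator $Q_c$ and its symbol $p(\xi,\eta)$, where $(\xi,\eta)$ is dual to $(x,y)$. Across a cell, a coefficient $b$ varies by $O(j^{-1/2})$, and $g(x)$ varies by $O(\sigma^{-2}j^{-1/2})$. By (3.5), each of
$$Q_cu_c-\chi_cwQv,\qquad\ell^{-1}Du_c,\qquad\ell^{-1}\mu u_c$$
is therefore a sum of terms of the three kinds
$$\ell^{-1}hDu,\qquad\sigma^{-1}\ell^{-1}hR_1Du,\qquad\mu\ell^{-1}hR_2u.\tag{3.15}$$
Here $h$ is supported in the cell and $|h|+|Dh|/\mu\lesssim1$.

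Define the multipliers
$$m=|p|+\frac{|\xi+\eta|+\mu}\ell,\qquad J=\bigl(1+\lambda^{-2}|(\xi,\eta)|^2\bigr)^{-1/2}.$$
The operator $Q_c$ is real and has no mixed derivatives. Its first-order coefficients in $x$ and in $y$ both have length comparable to $\lambda$. So for fixed $\eta$, the symbol $\pm p(\cdot,\eta)$ has the form in Lemma 9 after a linear change of variables. The same is true of $\pm p(\xi,\cdot)$ for fixed $\xi$.

Also, $V*k_\lambda$ is a constant times an average of translates of $V$. Its restriction to a ball containing the projection of a cell therefore has $[\,\cdot\,]\lesssim1$. Use Plancherel's theorem in one variable and Lemma 9 in the other, and sum over dyadic $\Lambda\ge\lambda$. This shows that
$$(V^\sharp)^{1/2}Jm^{-1/2}:\ L^2(\mathbb R^6)\to L^2(\tilde c)\quad\text{is bounded},\tag{3.16}$$
where $\tilde c$ is a fixed enlargement of the cell.

We next dispose of $\Sigma$. Since $J^{-4}$ is a differential operator, it can be moved onto the kernel of $\Sigma$. Hence
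$$\|\Sigma w^{-1}u_c\|_{\mathcal V}\lesssim\|(V^\sharp)^{1/2}J^4u_c\|_{L^2(\tilde c)}.$$
Write $u_c=m^{-1}(mu_c)$. Up to bounded multipliers, $mu_c$ is the sum of $\chi_cwQv$ and terms of the kinds (3.15). If $e$ is supported in the cell, then $\|m^{-1/2}we\|\lesssim\|e\|_-$. Using (3.16) and its dual, and summing squares over the cells, we get (3.13).

For (3.14), note that on the cell
$$w\lambda^{-1}\mathcal Tw^{-1}=\lambda^{-1}\mathcal T_c+O(j^{-1/2})R_1,$$
where $\mathcal T_c$ is $\mathcal T$ with frozen coefficients. Absorbing $R_1$ into $\Sigma$, we must estimate
$$(V^\sharp)^{1/2}J^4\,(\lambda^{-1}\mathcal T_c,\ j^{-1/2})\,u_c\quad\text{in }L^2(\tilde c).$$
By (3.4), we may replace $Du$ by $w\mathcal Hv$ in the terms of the first kind, at the cost of terms of the third kind. Then (3.16) handles $\chi_cwQv$ and the first two kinds.

For the third kind we claim that
$$\bigl\|(V^\sharp)^{1/2}J^4(\lambda^{-1}\mathcal T_c,\ j^{-1/2})\,m^{-1}\bigr\|_{L^2\to L^2(\tilde c)}\lesssim\sigma^2r^{1/8}(\mu/\ell)^{-1/2}.\tag{3.17}$$
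Put $\kappa=\mu r^{-1/4}$. Where $|\xi+\eta|\ge\kappa$, we have $m\ge r^{-1/4}\mu/\ell$, and (3.16) suffices.

Now suppose $|\xi+\eta|<\kappa$, and bound one factor $m^{-1/2}$ by $(\mu/\ell)^{-1/2}$. For the term with $j^{-1/2}$, (3.1) bounds what remains by
$$j^{-1/2}\kappa(\mu/\ell)^{-1/2}\le\sigma^2r^{1/4}.$$
For the term with $\mathcal T_c$, restrict to $|(\xi,\eta)|\lesssim\Lambda$, with $\Lambda\ge\lambda$ dyadic. Fix one of $\xi,\eta$, so that the other lies in a ball of radius $\kappa$. The covectors $\partial_xd$ and $-\partial_yd$ agree up to a relative error $O(\sigma r)$. So, in the notation of Lemma 9, the symbol of $\mathcal T_c$ is $O(\rho+\kappa\Lambda/\lambda)$. That lemma bounds what remains by
$$\sum_\Lambda\Bigl(\frac\lambda\Lambda\Bigr)^4\Bigl(\frac\Lambda\lambda\Bigr)^{3/2}\Bigl(\frac\kappa\lambda\Bigr)^{1/2}\lesssim\sigma^2r^{3/8}.$$
This proves (3.17).

Since $r\lesssim\sigma^{-100}$, the terms of the third kind contribute $O(\sigma^{-10}\|v\|_{+,2})$ in total. By (3.6), this is $O(\sigma^{-1}|||v|||_2)$. ∎

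**Proof of Proposition 8.** Let $w=e^{W+3\varphi/2}$, and replace $F$ by $e^{-\varphi(x)/2-\varphi(y)/2}F$. The conformal change adds $O(\sigma^2)$ to the potentials. So
$$e^{2\varphi}\Delta_xF=h_1\mathcal V,\qquad e^{2\varphi}\Delta_yF=h_2\mathcal V,$$
and the quantity $\mathcal E=\|h_1\|_{\mathcal V}+\|h_2\|_{\mathcal V}$ is at most $C\epsilon\|F\|_{\mathcal V}$ plus an expression like the right side of (2.3). Since $\mathcal V\ge dx\,dy$ and $\epsilon$ is small, it suffices to prove
$$\|F\|_{\mathcal V}\lesssim\mathcal E.\tag{3.18}$$

*Regularization.* Let $\vartheta$ be even, with $\vartheta(0)=1$ and $\hat\vartheta\in C_c^\infty(-1,1)$. Let $\theta_i(d)$ be a partition of unity with $d\approx2^i$ on $\operatorname{supp}\theta_i$. Put
$$\Phi_i=\vartheta\bigl(2^ij^{-1}\sqrt{-\Delta_x-\Delta_y}\bigr),\qquad\Psi=\chi\sum_i\theta_i(d)\,\Phi_i.$$
Here $\chi$ is a compactly supported cutoff of class $b$, with support as in Lemma 10. It equals $1$ within a large multiple of $1/\lambda$ of $\operatorname{supp}F$.

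Each $\Phi_i$ commutes with $\Delta_x$ and $\Delta_y$. By finite propagation speed [CGT82], its kernel over $\operatorname{supp}\theta_i$ is supported at scale $1/\lambda$. After rescaling by $\lambda$, that kernel is smooth and depends smoothly on the rescaled metric, by Duhamel's formula. Differentiating the rescaled metric with respect to the base point costs $O(\sigma)$.

So on the kernel of $\Psi$, each $D+D'$ costs $O(\sigma)$ and each $\partial_y+\partial_y'$ costs $O(1/r)$. It follows that both $\Psi$ and $j[\lambda^{-1}\mathcal T,\Psi]$ are smoothing. By (3.4) we have $[Q,b]=r^{-1}(bD+\nu R_1)$. Hence, for every moderate weight,
$$\|[Q,b]v\|_-\lesssim\|v\|_H,\qquad\|e^{2\varphi}[\Box,\Psi]v\|_-\lesssim\|v\|_+.\tag{3.19}$$
By duality, the second bound also holds for the transpose $\Psi^t$ with respect to $dV_{\tilde g}\,dV_{\tilde g}$.

The function $(\vartheta(s)-1)/s^2$ is $O((1+s^2)^{-1})$, and its Fourier transform is supported in $[-1,1]$. Apply the corresponding operator to $(\Delta_x+\Delta_y)F$. The spectral theorem, finite propagation speed and the dual of (3.8) show that the $H$-norms of $(\Phi_i-1)F$ over $\operatorname{supp}\theta_i$ have square sum $O(\mathcal E^2)$.

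Moreover,
$$[\Box,\Psi]F=\sum_i[\Box,\theta_i](\Phi_i-1)F,$$
and the same formula holds with $\Delta_y$ in place of $\Box$. With (3.6), (3.9) and (3.19), we obtain for $1\le k\le3$
$$\|\Psi^kF-F\|_H+\|e^{2\varphi}[\Box,\Psi^k]F\|_-+\|\lambda^{-1}we^{2\varphi}\Delta_y\Psi^kF\|\lesssim\mathcal E.\tag{3.20}$$

*Removing the rough source.* Define $w^*$ by $dV_{\tilde g}\,dV_{\tilde g}=ww^*e^{2\varphi}\,dx\,dy$. This weight is a sum of two power weights, because $e^{-W}$ is. Each summand divided by $w^*$ is a bounded multiplier on all our norms. So (3.13) holds for $w^*$.

Apply it to $\Psi^tv$ with $\Sigma=\Psi^t$, and use (3.19). In the norms for $w^*$, this gives
$$|\langle\Psi^2\Box F,v\rangle|\lesssim\mathcal E\,\|(\Psi^t)^2v\|_{\mathcal V}\lesssim\mathcal E\bigl(\|e^{2\varphi}\Psi^t\Box v\|_*+\|v\|_+\bigr),\qquad v\in C_c^\infty.$$
By the Hahn–Banach theorem, $\Psi^2\Box F=\Box\Psi F_0+e$. In the norms for $w$, the two new functions satisfy
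$$S(F_0)+\|F_0\|_++\|e^{2\varphi}e\|_-\lesssim\mathcal E.$$
Put $F_1=\Psi F_0$ and $F_2=\Psi^2F-F_1$. Both are smooth and compactly supported. By (3.9) and (3.20),
$$S(\lambda^{-1}\mathcal TF_1)+\|F_1\|_{+,2}+\|QF_2\|_-+\|\ell e^{2\varphi}\Delta_yF_2\|_-\lesssim\mathcal E.\tag{3.21}$$
For the last term we used $\ell^{3/2}\mu^{-1/2}\le\lambda^{-1}$ on $\Psi^2F$, and $\ell e^{2\varphi}\Delta_y=j\ell^{-1}R_2$ on $F_1$.

*The remainder.* By (3.9), (3.20) and (3.21),
$$|||F_2|||_2\lesssim|||F|||+\mathcal E\lesssim|||F_2|||+\mathcal E.$$
So the last term of (3.10) can be absorbed, and Lemma 10 gives
$$\|\lambda\mathcal MF_2\|_-+\|\ell^{-1}\mathcal HF_2\|_-+\sigma^{-1}|||F_2|||_2\lesssim\mathcal E.\tag{3.22}$$

Write $w=\theta(d)w_0$, where $w_0$ is the power weight $(d/d_0)^je^{3\varphi/2}$. By (3.3),
$$w_0Q(\theta F_2)=wQF_2+\lambda hw\mathcal MF_2,\qquad|h|+|Dh|/\nu\lesssim1.$$
Apply (3.14) with the weight $w_0$, the function $\theta F_2$ and the operator $\Sigma=\theta\Psi\theta^{-1}$. By (3.21) and (3.22),
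$$S(\Psi\lambda^{-1}\mathcal TF_2)\lesssim\mathcal E.\tag{3.23}$$

*Conclusion.* Apply (3.12) to $\Psi^3F$ with $\omega_1=V^\sharp w^2$. Using (3.8), (3.20), (3.21) and (3.23), we find
$$\begin{aligned}S(F)&\lesssim\mathcal E+S(\lambda^{-1}\mathcal T\Psi^3F)\\&\lesssim\mathcal E+j^{-1}S(F)+S\bigl(\Psi\lambda^{-1}\mathcal T(F_1+F_2)\bigr)\lesssim\mathcal E+j^{-1}S(F).\end{aligned}$$
Hence $S(F)\lesssim\mathcal E$ for $j\ge j_0$. Finally,
$$\|F\|_{\mathcal V}\lesssim\|F-\Psi F\|_H+S(F)\lesssim\mathcal E,$$
which is (3.18). This proves Proposition 8, and with it Thm. 4. ∎

## 4. Remarks

(i) Thm. 2 makes no assumption at infinity or on the inaccessible boundary. In particular, it applies to the outgoing resolvent at a single energy. Thus point-source scattering data on any open set determine a real, compactly supported admissible measure on $\mathbb R^3$.

One may also delete from $N$ a closed set with connected complement. In this way Thm. 2 allows isolated singularities of any strength, such as inverse-square poles, provided a Green operator exists. The potentials then agree off the deleted set.

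(ii) The proof is specific to dimension three. In higher dimensions the kernels in Lemma 9 are not dominated by the Newtonian kernel, and we make no claim about form-bounded measures there.

(iii) The hypothesis is placed on $|q|$, so no cancellation in $q$ is used. Distributions that are form-bounded only because they oscillate, such as general elements of $W^{-1,3}$, are not covered. The metric is also assumed known. It would be interesting to recover the conformal class and an admissible measure at the same time.
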